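\documentclass[onecolumn,12pt]{IEEEtran}
\usepackage{cite,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\mb}[1]{\mathbf{#1}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\W}{\mathbf{W}}

\begin{document}

\title{A Superlinear Lower Bound for Real Sums-of-Squares Formulas and
Orthogonal Space-Time Block Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper addresses Hurwitz's problem of writing a product of two sums of $n$
squares as a sum of as few squares of real bilinear forms as possible. The lower
bounds available for this problem have been linear in $n$. We prove that
$\Omega(n^{19/16}/(\ln n)^{1/4})$ squares are necessary. The proof views a
formula as an orthogonal space-time block code and measures the interference
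which the code causes at its own linear receiver. A high rate forces this
interference to be large, whereas we show, using tensor powers of the code, that
a short delay forces it to be small. It also follows that every real or complex
orthogonal code of rate $R$ for $M$ antennas, with arbitrary linear processing,
has delay $\Omega(R^{5/3}M^{3/2}/(\ln M)^{2/3})$.
\end{abstract}

\begin{IEEEkeywords}
Composition of quadratic forms, decoding delay, Hurwitz problem, interference,
OSTBC, sums of squares.
\end{IEEEkeywords}

\section{Introduction}

Orthogonal space-time block codes (OSTBCs) deliver full transmit diversity while
allowing each symbol to be detected separately \cite{alamouti98,tarokh99}. Their
cost is paid in rate and in delay. A real OSTBC which sends $N$ symbols from $M$
antennas in $\tau$ time slots is the same object as an identity
\begin{align}\label{eq:sos}
(h_1^2+\cdots+h_M^2)(x_1^2+\cdots+x_N^2)=z_1^2+\cdots+z_\tau^2 ,
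\end{align}
where each $z_c$ is a real bilinear form in $\mb h$ and $\mb x$. The question of
which sizes occur was raised by Hurwitz in 1898 \cite{hurwitz98}, and is the
subject of the monograph \cite{shapiro00}.

Let $\tau^*(n)$ denote the least $\tau$ when $M=N=n$. Hurwitz showed that
$\tau^*(n)=n$ only for $n=1,2,4,8$, and the Hurwitz--Radon matrices
\cite{radon22} give $\tau^*(n)=O(n^2/\ln n)$. Lower bounds have come mainly from
algebraic topology \cite{hopf41,james63,lam85}, and the best asymptotic one
recorded in \cite{hwy11} is $(2-o(1))n$. Many of these arguments use only that
$\mb z\neq\mb 0$ whenever $\mb h,\mb x\neq\mb 0$. Polynomial multiplication has
this property with $\tau=2n-1$, so such arguments cannot go further. Hrube\v{s},
Wigderson and Yehudayoff \cite{hwy11,hwy13} obtained $\Omega(n^{6/5})$ for
formulas with \emph{integer} coefficients. In that case each product $h_ix_a$
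occurs in exactly one of the forms, and the problem is combinatorial. For real
coefficients, and even for rational ones, it has to our knowledge remained open
whether $O(n)$ squares suffice.

The coding literature has a matching gap. Rates of complex OSTBCs were bounded
in \cite{liang03,wang03}. For codes without linear processing, the delay is
known to be exponential in $M$ at the maximal rate \cite{adams07,adams10}, and
for the balanced codes of rate $1/2$ \cite{liu13}. These results do not exclude
a code with a small constant rate and a delay proportional to $M$.

In this paper, we prove that $\tau^*(n)=\Omega(n^{19/16}/(\ln n)^{1/4})$, which
rules out both possibilities. A quantity related to our proof appears in the study of ad
hoc networks by Louie, McKay and Collings \cite{louie11}. To analyze OSTBC links
in a Poisson field, they summarized a code by a single count $N_I$, which
measures the interference that one user of the code causes at the combiner of
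another. They observed that, among the codes they compared, $N_I$ grows with the
rate. They used this to choose between given codes, and did not consider which
codes exist. Our obstruction is a similar measure, defined for arbitrary codes: the
rate bounds it from below, and we show that the size of the code bounds it from
above.

The upper bound is the main step. We examine the largest gain of the $K$-fold
tensor power of the code. Strong interference lets us construct inputs with a very
large gain. On the other hand, a sign cancellation shows that the gain can grow
substantially only at every second tensor factor. For $K$ of logarithmic size,
the two estimates are incompatible unless the interference is small.

Several of our tools have a history elsewhere. The third moment of a partial
transpose was used to detect tripartite entanglement in \cite{nezami20}. Our
inputs are matrix product states \cite{fannes92}, and we control their lengths by
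the operator Hilbert space norm of \cite{pisier96}. The growth of such gains
under tensor powers was studied for random quantum channels in
\cite{hayden08,montanaro13}, with the partial transpose providing the upper bound
in \cite{montanaro13}. Tensor contractions were used in \cite{rost96} to reprove
the case $M=N=\tau$ of Hurwitz's theorem. All that we need is proved below.

\section{System Model}

Throughout, $\|\cdot\|$ is the Euclidean norm of a vector or the operator norm of
a matrix, and $\mb e_i$ is the $i$th standard basis vector. Matrices and vectors
are real unless stated otherwise. The constants in $O(\cdot)$ and
$\Omega(\cdot)$ are absolute.

\subsection{Real and Complex OSTBCs}

A \emph{real code of size} $[M,N,\tau]$ is a bilinear map
$T:\RR^M\times\RR^N\to\RR^\tau$ such that
\begin{align}\label{eq:norm}
\|T(\mb h,\mb x)\|=\|\mb h\|\,\|\mb x\|\qquad\text{for all }\mb h,\mb x .
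\end{align}
This is (\ref{eq:sos}) with $\mb z=T(\mb h,\mb x)$. In a communication link,
$\mb x$ holds the symbols, $\mb h$ is the channel, and $\mb z$ is the noiseless
received block. The \emph{delay} is $\tau$ and the \emph{rate} is $R=N/\tau$.
Since $T(\mb e_1,\cdot)$ is injective, $R\le1$. We write $t_{iac}$ for the $c$th
coordinate of $T(\mb e_i,\mb e_a)$. The letters $i,j,l$ index antennas, $a,b$
index symbols, and $c$ indexes time slots.

A \emph{complex code} of size $[M,N,\tau]$ is a complex $M\times\tau$ matrix
$\mb X(\mb x)$ whose entries are complex linear combinations of the coordinates
of $\mb x\in\CC^N$ and their conjugates, and which satisfies
$\mb X\mb X^\dagger=\|\mb x\|^2\I_M$. The map
$(\mb h,\mb x)\mapsto\mb h^T\mb X(\mb x)$ on $\CC^M\times\CC^N$ is bilinear over
$\RR$ and satisfies (\ref{eq:norm}). It is therefore a real code of size
$[2M,2N,2\tau]$ with the same rate, and it suffices to analyze real codes.

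\subsection{The Interference Matrix}

Let $\mb T$ be the $\tau\times MN$ matrix with columns $T(\mb e_i,\mb e_a)$. We
call $\G=\mb T^T\mb T$ the \emph{interference matrix}. Its entries are
\begin{align}
G_{ia,jb}=\sum_c t_{iac}\,t_{jbc} .
\end{align}
It is positive semidefinite (p.s.d.), with trace $MN$ and rank at most $\tau$.
For an $MN\times MN$ matrix $\mb F$, define the partial transpose $\mb F^\Gamma$
and the $N\times N$ partial trace $\tr_1\mb F$ by
\begin{align}
F^\Gamma_{ia,jb}=F_{ja,ib},\qquad [\tr_1\mb F]_{ab}=\sum_i F_{ia,ib} .
\end{align}
Polarizing the square of (\ref{eq:norm}) in both arguments gives
$G_{ia,jb}+G_{ja,ib}=2\delta_{ij}\delta_{ab}$, that is,
\begin{align}\label{eq:key}
\G^\Gamma=2\I-\G .
\end{align}

We will also use the three families of slices
\begin{align}
[\mb A_i]_{ca}=[\mb B_a]_{ci}=[\mb C_c]_{ai}=t_{iac},
\end{align}
which have sizes $\tau\times N$, $\tau\times M$ and $N\times M$ respectively. By
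(\ref{eq:key}), $\mb A_i^T\mb A_i=\I_N$ and $\mb B_a^T\mb B_a=\I_M$. Hence
\begin{align}\label{eq:slices}
\sum_c\mb C_c\mb C_c^T=\sum_i\mb A_i^T\mb A_i=M\I_N,\qquad
\sum_c\mb C_c^T\mb C_c=\sum_a\mb B_a^T\mb B_a=N\I_M .
\end{align}
The $\tau\times\tau$ matrix
\begin{align}\label{eq:W}
\W=\mb T\mb T^T=\sum_i\mb A_i\mb A_i^T=\sum_a\mb B_a\mb B_a^T
\end{align}
has the same nonzero eigenvalues as $\G$. It is a sum of $M$ orthogonal
projections, so $\|\G\|\le M$.

\subsection{Performance Measures}

We use three measures of a code. The first is its \emph{interference count}. A
receiver with channel $\mb h$ estimates the $a$th symbol by correlating with the
unit vector $T(\mb h,\mb e_a)/\|\mb h\|$. Suppose that a second user contributes
$T(\mb h',\mb x')$, where $\mb h,\mb h',\mb x'$ are independent standard Gaussian
vectors. The mean interference power at the combiner output, averaged over $a$,
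is then $\sum G_{ia,jb}^2/(MN)$. We accordingly define $N_I$ by
\begin{align}
\frac{N_I}{M}=\frac{\tr\G^2}{MN} .
\end{align}
If every entry of the code matrix is $0$ or $\pm x_a$, then $\W$ is diagonal and
lists the number of active antennas in each slot. In that case $N_I$ is the
number of nonzero entries in the slots carrying a given symbol, averaged over the
symbols. This is the count introduced in \cite{louie11}.

The second measure is the corresponding third moment, which we call the
\emph{interference level},
\begin{align}
\mu=\left(\frac{\tr\G^3}{MN}\right)^{1/2} .
\end{align}
Applying the Cauchy--Schwarz inequality to the eigenvalues of $\G$ gives
$(\tr\G)^2\le\min(\tau,MN)\tr\G^2$ and $(\tr\G^2)^2\le\tr\G\,\tr\G^3$. Together
with $\|\G\|\le M$, these yield
\begin{align}\label{eq:chain}
\max(1,MR)\le\frac{N_I}{M}\le\mu\le M .
\end{align}
The first inequality is a Welch bound \cite{welch74}. It extends the trade-off
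between rate and interference seen in \cite{louie11} to all codes.

\emph{Example:} Sending one symbol from one antenna at a time gives
$T(\mb h,\mb x)=\mb h\otimes\mb x$. Here $\G=\I$ and $MR=N_I/M=\mu=1$. At the
other extreme, multiplication of complex numbers, quaternions or octonions has
$R=1$, and so $N_I/M=\mu=M$. \hfill$\Box$

The third measure is the \emph{gain} of a tensor power. For
$\mb p\in(\RR^M)^{\otimes k}$ and $\mb q\in(\RR^N)^{\otimes k}$, let
$T^{\otimes k}(\mb p,\mb q)$ be the vector with coordinates
\begin{align}
\sum_{i_1,\ldots,i_k}\ \sum_{a_1,\ldots,a_k}
p(i_1,\ldots,i_k)\,q(a_1,\ldots,a_k)\prod_{m=1}^k t_{i_ma_mc_m},
\end{align}
indexed by $(c_1,\ldots,c_k)$, and set
\begin{align}
\gamma_k=\max_{\|\mb p\|=\|\mb q\|=1}\|T^{\otimes k}(\mb p,\mb q)\|^2,
\qquad\gamma_0=1 .
\end{align}
By (\ref{eq:norm}), $\gamma_1=1$. For $k\ge2$ the gain can be much larger, since
$T^{\otimes k}$ need not satisfy (\ref{eq:norm}).

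\section{Gain and Interference: Finite-Size Analysis}

In this section we bound the gain from both sides, and then eliminate it to
obtain a bound on the interference.

\subsection{Lower Bound on the Gain}

\begin{theorem}\label{th:lower}
If a real code of size $[M,N,\tau]$ has $\mu\ge8$, then for every even $K\ge2$,
\begin{align}\label{eq:lower}
\gamma_K\ge\frac{1}{M^4N^2}\left(\frac{\mu^3}{64MN}\right)^K .
\end{align}
\end{theorem}
\begin{IEEEproof}
See Appendix \ref{app:lower}.
\end{IEEEproof}

The prefactor in (\ref{eq:lower}) does not depend on $K$, and its $K$th root is
bounded below once $K$ is of order $\ln(MN)$. A code with $M=N=n$ and
$\tau=O(n)$ would have $\mu=\Omega(n)$ by (\ref{eq:chain}). Its gain would then
grow by a factor $\Omega(n)$ per tensor factor.

\subsection{Upper Bound on the Gain}

We say that a number $\eta$ is \emph{admissible} for a code if there are p.s.d.\
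matrices $\G_1,\G_2$ with
\begin{align}\label{eq:admissible}
\G=\G_1+\G_2,\qquad\|\G_1\|+\|\tr_1\G_2\|\le\eta .
\end{align}
Taking $\G_2=\mb 0$ shows that every $\eta\ge\|\G\|$ is admissible, and in
particular $\eta=M$.

\begin{theorem}\label{th:upper}
If $\eta$ is admissible for a real code, then for every even $K\ge2$,
\begin{align}\label{eq:upper}
\gamma_K\le\bigl(2K\max(\eta,2K)\bigr)^{K/2} .
\end{align}
\end{theorem}
\begin{IEEEproof}
See Appendix \ref{app:upper}.
\end{IEEEproof}

Two remarks explain the exponent $K/2$:
\begin{itemize}
\item One more tensor factor multiplies the gain by at most $\eta$. When the new
number of factors is odd, however, the minus sign in (\ref{eq:key}) cancels the
leading term. For example, $\gamma_3\le3\gamma_2+4$.
\item The exponent cannot be reduced. Taking $\mb p$ and $\mb q$ to be normalized
identity matrices gives $\gamma_2\ge N_I/M$, and tensor products of these give
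$\gamma_K\ge(N_I/M)^{K/2}$. For the rate-one Hurwitz--Radon codes this is
$M^{K/2}$.
\end{itemize}

\subsection{Upper Bound on the Interference}

\begin{corollary}\label{cor:interference}
Let $\eta$ be admissible for a real code of size $[M,N,\tau]$, and let
$L\ge\ln(MN)$ be a positive integer. If $\mu\ge8$, then
\begin{align}\label{eq:interference}
\mu^3\le64e\,MN\sqrt{8L\max(\eta,8L)} .
\end{align}
\end{corollary}
\begin{IEEEproof}
Put $K=4L$ in (\ref{eq:lower}) and (\ref{eq:upper}), take $K$th roots, and use
$(M^4N^2)^{1/K}\le(MN)^{1/L}\le e$.
\end{IEEEproof}

For $M=N=n$ and $\eta=n$, this gives $N_I/M\le\mu=O(n^{5/6}(\ln n)^{1/6})$. By
(\ref{eq:chain}), we already have $\tau^*(n)=\Omega(n^{7/6}/(\ln n)^{1/6})$. In
the next section we improve the exponent by discarding part of the symbol space,
so that a smaller $\eta$ becomes admissible.

\section{Delay: Asymptotic Analysis}

The following theorem is our main result.

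\begin{theorem}\label{th:main}
Let $MN\ge3$ and $L=\lceil\ln(MN)\rceil$. Every real formula (\ref{eq:sos})
satisfies
\begin{align}\label{eq:main}
\tau\ge\frac{M^{9/16}N^{5/8}}{174\,L^{1/4}} .
\end{align}
In particular, $\tau^*(n)=\Omega\bigl(n^{19/16}/(\ln n)^{1/4}\bigr)$.
\end{theorem}
\begin{IEEEproof}
See Appendix \ref{app:main}.
\end{IEEEproof}

\subsection{Codes with a Prescribed Rate}

\begin{corollary}\label{cor:rate}
Every real or complex code of rate $R$ for $M\ge2$ antennas has
\begin{align}
\tau=\Omega\left(\frac{R^{5/3}M^{3/2}}{(\ln M)^{2/3}}\right).
\end{align}
\end{corollary}
\begin{IEEEproof}
It suffices to treat real codes with $M\ge3$. Since $R\le1$, we may assume that
$\tau\le M^{3/2}$. Then $N\le M^{3/2}$ and $L=O(\ln M)$. Substituting $N=R\tau$
into (\ref{eq:main}) gives $\tau^{3/8}\ge M^{9/16}R^{5/8}/(174L^{1/4})$, and we
raise this to the power $8/3$.
\end{IEEEproof}

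This has the following consequences for large arrays:
\begin{itemize}
\item At any fixed rate $R>0$, however small, the delay is at least
$M^{3/2-o(1)}$.
\item If the delay is $O(M)$, then $R=O(M^{-3/10}(\ln M)^{2/5})$.
\end{itemize}

\subsection{Special Case: Temporally White Codes}

The matrix $\W$ is the covariance of the interfering block $T(\mb h',\mb x')$,
and its mean eigenvalue is $MR$. The interference is white in time when
$\|\W\|=MR$. For codes which are close to white, we obtain a larger exponent.

\begin{corollary}\label{cor:white}
With $M,N,L$ as in Theorem \ref{th:main}, a real code with $\|\W\|\le\kappa MR$
has $\tau=\Omega\bigl((MN)^{3/5}/(\kappa L)^{1/5}\bigr)$.
\end{corollary}
\begin{IEEEproof}
Necessarily $\kappa\ge1$, and $\eta=\kappa\mu$ is admissible by
(\ref{eq:chain}). By Corollary \ref{cor:interference}, either $\mu<8$, or
$\mu^3=O(MNL)$, or $\mu^{5/2}=O(MN\sqrt{\kappa L})$. In each case
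$\mu=O((MN)^{2/5}(\kappa L)^{1/5})$. Finally, $\tau\ge MN/\mu$ by
(\ref{eq:chain}).
\end{IEEEproof}

\subsection{Comparison}

Table \ref{table:compare} places these results beside the earlier ones.

\begin{table}[!h]
\caption{Lower bounds on the number of squares for $M=N=n$.}
\label{table:compare}
\centering
\begin{tabular}{|c|c|c|}
\hline
Coefficients & Lower bound & Source\\
\hline
Real & $(2-o(1))n$ & Topological methods; see \cite{hwy11}\\
Integer & $\Omega(n^{6/5})$ & \cite{hwy11,hwy13}\\
Real & $\Omega(n^{19/16}/(\ln n)^{1/4})$ & Theorem \ref{th:main}\\
Real, temporally white & $\Omega(n^{6/5}/(\ln n)^{1/5})$ &
Corollary \ref{cor:white}\\
\hline
\end{tabular}
\end{table}

The scope of Theorem \ref{th:main} is limited in three ways:
\begin{itemize}
\item It is an asymptotic statement. We have not optimized the constant, and
(\ref{eq:main}) overtakes $2n$ only when $n$ is of the order of $10^{16}$.
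\item Within the subclass of integer formulas, the exponent $6/5$ of
\cite{hwy13} remains slightly larger than our $19/16$.
\item The proof uses the positivity of $\G$. It covers complex OSTBCs, which
involve squared moduli, but not the identity (\ref{eq:sos}) with complex
coefficients. For the latter, $O(n^{1.62})$ squares suffice \cite{hrubes24}, and
a lower bound $n^{1+\epsilon}$ would imply exponential lower bounds for
noncommutative circuits computing the permanent \cite{hwy11}. We make no claim
about that problem.
\end{itemize}

\section{Conclusion}

We have shown that real sums-of-squares formulas of linear size do not exist. The
argument rests on the interference which an orthogonal code causes at its own
receiver. This quantity is bounded below by the rate, and bounded above through
the tensor powers of the code. The main findings are:
\begin{itemize}
\item A product of two sums of $n$ squares requires at least $n^{19/16-o(1)}$
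squares of real bilinear forms.
\item No family of real or complex OSTBCs combines a constant rate with a delay
proportional to the number of antennas, whatever linear processing is allowed.
\end{itemize}
We have not determined the exact order of $\tau^*(n)$, nor whether every constant
rate forces a superpolynomial delay.

\appendices

\section{Proof of Theorem \ref{th:lower}}\label{app:lower}

We begin with two lemmas. For a finite family $\mb D=(\mb D_m)$ of matrices of
equal size, write $\mb E(\mb D)=\sum_m\mb D_m\otimes\mb D_m$. The second lemma is
an instance of the contraction property of monotone metrics \cite{petz96}, for
which we give a direct proof.

\begin{lemma}\label{lem:rowcol}
$\|\mb E(\mb D)\|^2\le\bigl\|\sum_m\mb D_m\mb D_m^T\bigr\|\,
\bigl\|\sum_m\mb D_m^T\mb D_m\bigr\|$.
\end{lemma}
\begin{IEEEproof}
$\mb E(\mb D)$ is the product of the block row with blocks $\mb D_m\otimes\I$ and
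the block column with blocks $\I\otimes\mb D_m$. The squared norms of these two
matrices are the two factors on the right.
\end{IEEEproof}

\begin{lemma}\label{lem:weight}
Suppose that $\sum_m\mb D_m^T\mb D_m=\nu\I$ and that
$\mb S=\sum_m\mb D_m\mb D_m^T$ is invertible. Then the family
$\tilde{\mb D}_m=\mb S^{-1/4}\mb D_m$ satisfies
$\|\mb E(\tilde{\mb D})\|^2\le\nu$.
\end{lemma}
\begin{IEEEproof}
We have $\mb E(\tilde{\mb D})^T\mb E(\tilde{\mb D})=\mb E(\mb F)$, where
$\mb F_{mm'}=\mb D_m^T\mb S^{-1/2}\mb D_{m'}$. Now
\begin{align*}
\sum_{m,m'}\mb F_{mm'}\mb F_{mm'}^T
=\sum_m\mb D_m^T\mb S^{-1/2}\mb S\,\mb S^{-1/2}\mb D_m=\nu\I .
\end{align*}
Since $\mb F_{mm'}^T=\mb F_{m'm}$, we also have
$\sum\mb F_{mm'}^T\mb F_{mm'}=\nu\I$. Lemma \ref{lem:rowcol} gives
$\|\mb E(\mb F)\|\le\nu$.
\end{IEEEproof}

Replacing $\RR^\tau$ by the column space of $\mb T$ changes neither $\G$ nor
$\gamma_K$, so we may assume that $\W$ is invertible. Put
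\begin{align}
\mb P_i=\W^{-1/4}\mb A_i,\qquad\mb Q_a=\mb B_a^T\W^{-1/4} .
\end{align}
By (\ref{eq:slices}), (\ref{eq:W}) and the two lemmas,
\begin{align}\label{eq:OH}
\|\mb E(\mb P)\|^2\le M,\qquad\|\mb E(\mb Q)\|^2\le N,\qquad
\|\mb E(\mb C)\|^2\le MN .
\end{align}
For $\mb Q$ we have used the fact that transposing every member of a family
transposes $\mb E$. The proof consists of two estimates for the norm of
\begin{align}
\mb\Theta=\sum_{i,a,c}t_{iac}\,\mb P_i\otimes\mb Q_a\otimes\mb C_c ,
\end{align}
which maps $\RR^N\otimes\RR^\tau\otimes\RR^M$ to
$\RR^\tau\otimes\RR^M\otimes\RR^N$.

\subsection{Bounding $\|\mb\Theta\|$ by the Interference Level}

Consider the vectors
\begin{align}
\mb u=\sum_{l,b,c'}t_{lbc'}\,\mb e_b\otimes\W^{1/4}\mb e_{c'}\otimes\mb e_l,
\qquad
\mb v=\sum_{j,b',c''}t_{jb'c''}\,\W^{1/4}\mb e_{c''}\otimes\mb e_j\otimes
\mb e_{b'} .
\end{align}
Each has squared length $\tr(\W^{1/2}\mb T\mb T^T)=\tr\G^{3/2}$. The powers of
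$\W$ cancel in $\mb v^T\mb\Theta\mb u$. Summing over all indices, we find
\begin{align}
\mb v^T\mb\Theta\mb u
&=\sum t_{iac}\,t_{lbc'}\,t_{jb'c''}\,
[\mb A_i]_{c''b}\,[\mb B_a]_{c'j}\,[\mb C_c]_{b'l}\notag\\
&=\sum(t_{iac}t_{lb'c})(t_{jb'c''}t_{ibc''})(t_{lbc'}t_{jac'})\notag\\
&=\sum G_{ia,lb'}\,G_{jb',ib}\,G_{lb,ja}\notag\\
&=\sum G^\Gamma_{la,ib'}\,G^\Gamma_{ib',jb}\,G^\Gamma_{jb,la}
=\tr\bigl((\G^\Gamma)^3\bigr) .
\end{align}
For $g\ge0$,
\begin{align*}
(g-2)^3-\left(\frac{g^3}{4}-8\right)=\frac34\,g(g-4)^2\ge0 .
\end{align*}
Applying this to the $MN$ eigenvalues of $\G$, and using (\ref{eq:key}) and
$\mu\ge8$, we obtain
\begin{align}
-\mb v^T\mb\Theta\mb u=\tr\bigl((\G-2\I)^3\bigr)
\ge MN\left(\frac{\mu^2}{4}-8\right)\ge\frac{MN\mu^2}{8} .
\end{align}
By H\"older's inequality,
$\|\mb u\|\,\|\mb v\|=\tr\G^{3/2}\le(\tr\G)^{3/4}(\tr\G^3)^{1/4}=MN\mu^{1/2}$.
Therefore
\begin{align}\label{eq:thetalow}
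\|\mb\Theta\|^2\ge\mu^3/64 .
\end{align}

\subsection{Bounding $\|\mb\Theta\|$ by the Gain}

For a family $\mb D$ and even $K$, let $\mb s(\mb D)$ be the real vector with
coordinates
\begin{align}
\tr\bigl(\mb D_{m_1}^T\mb D_{m_2}\cdots\mb D_{m_{K-1}}^T\mb D_{m_K}\bigr),
\end{align}
indexed by $(m_1,\ldots,m_K)$. The trace of a tensor product is the product of
the traces, so
\begin{align}
\|\mb s(\mb D)\|^2=\tr\Bigl(\bigl(\mb E(\mb D)^T\mb E(\mb D)\bigr)^{K/2}\Bigr)
\le\operatorname{rank}\bigl(\mb E(\mb D)\bigr)\,\|\mb E(\mb D)\|^K .
\end{align}
The matrices $\mb E(\mb P)$, $\mb E(\mb Q)$ and $\mb E(\mb C)$ have $N^2$
columns, $M^2$ rows and $M^2$ columns respectively. Hence, by (\ref{eq:OH}),
\begin{align}\label{eq:lengths}
\|\mb s(\mb P)\|^2\,\|\mb s(\mb Q)\|^2\,\|\mb s(\mb C)\|^2\le M^4N^2(MN)^K .
\end{align}
Expanding each of the $K$ factors of $(\mb\Theta^T\mb\Theta)^{K/2}$ in the same
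way gives
\begin{align}
\|\mb\Theta\|^K\le\tr\bigl((\mb\Theta^T\mb\Theta)^{K/2}\bigr)
=\mb s(\mb C)^T\,T^{\otimes K}\bigl(\mb s(\mb P),\mb s(\mb Q)\bigr) .
\end{align}
By the definition of $\gamma_K$ and (\ref{eq:lengths}), it follows that
$\|\mb\Theta\|^{2K}\le\gamma_K\,M^4N^2(MN)^K$. Combining this with
(\ref{eq:thetalow}) proves (\ref{eq:lower}).

\section{Proof of Theorem \ref{th:upper}}\label{app:upper}

For unit vectors $\mb p\in(\RR^M)^{\otimes k}$ and $\mb q\in(\RR^N)^{\otimes k}$,
and $MN\times MN$ matrices $\mb F_1,\ldots,\mb F_k$, write
\begin{align}\label{eq:bracket}
\langle\mb F_1,\ldots,\mb F_k\rangle
=\sum_{\mb i,\mb j,\mb a,\mb b}p(\mb i)\,p(\mb j)\,q(\mb a)\,q(\mb b)
\prod_{m=1}^k[\mb F_m]_{i_ma_m,\,j_mb_m} .
\end{align}
After reordering the tensor factors, this is the quadratic form of
$\mb F_1\otimes\cdots\otimes\mb F_k$ at $\mb p\otimes\mb q$. It is thus linear in
each $\mb F_m$, and nonnegative when every $\mb F_m$ is p.s.d. Moreover,
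$\langle\G,\ldots,\G\rangle=\|T^{\otimes k}(\mb p,\mb q)\|^2$.

For $J\subseteq\{1,\ldots,k\}$, let $w_J$ be the value of (\ref{eq:bracket}) when
$\mb F_m=\I$ for $m\in J$ and $\mb F_m=\G$ for $m\notin J$.

\begin{lemma}\label{lem:marginal}
$0\le w_J\le\gamma_{k-|J|}$.
\end{lemma}
\begin{IEEEproof}
Let $\mb p_\alpha$ and $\mb q_\beta$ be the slices of $\mb p$ and $\mb q$
obtained by fixing the indices in the positions $J$ to the values $\alpha$ and
$\beta$. Then
\begin{align*}
w_J=\sum_{\alpha,\beta}
\bigl\|T^{\otimes(k-|J|)}(\mb p_\alpha,\mb q_\beta)\bigr\|^2
\le\gamma_{k-|J|}\sum_{\alpha,\beta}\|\mb p_\alpha\|^2\|\mb q_\beta\|^2 ,
\end{align*}
and the last sum equals one.
\end{IEEEproof}

\begin{lemma}\label{lem:step}
If $\eta$ is admissible, then $\gamma_k\le\eta\,\gamma_{k-1}$ for all $k\ge1$.
\end{lemma}
\begin{IEEEproof}
Let $\G_1,\G_2$ be as in (\ref{eq:admissible}). Since $\|\G_1\|\I-\G_1$ is
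p.s.d., Lemma \ref{lem:marginal} gives
\begin{align}\label{eq:part1}
\langle\G,\ldots,\G,\G_1\rangle\le\|\G_1\|\,\gamma_{k-1} .
\end{align}
Next write $\G_2=\sum_\ell\mb y_\ell\mb y_\ell^T$,
$\mb p=\sum_i\mb p_i\otimes\mb e_i$ and $\mb q=\sum_a\mb q_a\otimes\mb e_a$, and
put $\mb r_{\ell i}=\sum_a y_\ell(i,a)\,\mb q_a$. By the triangle and
Cauchy--Schwarz inequalities, and since $\sum_i\|\mb p_i\|^2=1$,
\begin{align}\label{eq:part2}
\langle\G,\ldots,\G,\G_2\rangle
&=\sum_\ell\Bigl\|\sum_iT^{\otimes(k-1)}(\mb p_i,\mb r_{\ell i})\Bigr\|^2
\le\gamma_{k-1}\sum_{\ell,i}\|\mb r_{\ell i}\|^2\notag\\
&=\gamma_{k-1}\sum_{a,b}[\tr_1\G_2]_{ab}\,\mb q_a^T\mb q_b
\le\|\tr_1\G_2\|\,\gamma_{k-1} .
\end{align}
The last step holds because the matrix $(\mb q_a^T\mb q_b)$ is p.s.d.\ with unit
trace. Adding (\ref{eq:part1}) and (\ref{eq:part2}), and maximizing over $\mb p$
and $\mb q$, completes the proof.
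\end{IEEEproof}

\begin{lemma}\label{lem:odd}
If $k$ is odd, then
\begin{align}
\gamma_k\le\frac12\sum_{\substack{1\le j\le k\\ j\text{ odd}}}
\binom kj2^j\gamma_{k-j} .
\end{align}
\end{lemma}
\begin{IEEEproof}
Interchanging the summation variables $\mb i$ and $\mb j$ in (\ref{eq:bracket})
shows that
$\langle\G,\ldots,\G\rangle=\langle\G^\Gamma,\ldots,\G^\Gamma\rangle$.
Substituting (\ref{eq:key}) and expanding,
\begin{align*}
w_\emptyset=\sum_J2^{|J|}(-1)^{k-|J|}w_J .
\end{align*}
Because $k$ is odd, the term $J=\emptyset$ equals $-w_\emptyset$, and all other
terms with $|J|$ even are nonpositive. Hence
$2w_\emptyset\le\sum_{|J|\text{ odd}}2^{|J|}w_J$. We now apply Lemma
\ref{lem:marginal} and maximize over $\mb p$ and $\mb q$.
\end{IEEEproof}

To prove the theorem, put $\xi=2K\max(\eta,2K)$, so that $2K/\sqrt\xi\le1$. We
show by induction that $\gamma_m\le\xi^{m/2}$ for all even $m\le K$. This is
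true for $m=0$. Let $k<K$ be odd, and suppose that it is true for all even $m<k$.
By Lemma \ref{lem:odd}, the bound $\binom kj\le K^j/j!$, and the inequality
$\sinh y\le2y$ for $0\le y\le1$,
\begin{align}
\gamma_k\le\frac{\xi^{k/2}}{2}\sinh\left(\frac{2K}{\sqrt\xi}\right)
\le2K\xi^{(k-1)/2} .
\end{align}
Lemma \ref{lem:step} then gives
$\gamma_{k+1}\le2K\eta\,\xi^{(k-1)/2}\le\xi^{(k+1)/2}$, which completes the
induction. The case $m=K$ is (\ref{eq:upper}).

\section{Proof of Theorem \ref{th:main}}\label{app:main}

Note that $L\ge2$. Let $V$ be a nonzero subspace of $\RR^N$, and let the columns
of $\mb U$ be an orthonormal basis of $V$. Restricting $T$ to $\RR^M\times V$
gives a code of size $[M,\dim V,\tau]$ with interference matrix
$\G_V=(\I_M\otimes\mb U)^T\G(\I_M\otimes\mb U)$. Its interference level $\mu(V)$
does not depend on the basis, is continuous on each Grassmannian, and lies in
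$[1,M]$ by (\ref{eq:chain}).

By compactness, we may choose $V$ to minimize $\mu(V)/(\dim V)^L$ over all
nonzero subspaces. Write $d=\dim V$ and $\mu_0=\mu(V)$. Comparing $V$ with
$\RR^N$ gives $(N/d)^L\le\mu(\RR^N)/\mu_0\le M\le e^L$, so $d\ge N/e$. By
(\ref{eq:chain}) for the restricted code,
\begin{align}
\tau\ge\frac{Md}{\mu_0}\ge\frac{MN}{e\,\mu_0} .
\end{align}
Since $64e<174$, it remains to show that
\begin{align}\label{eq:goal}
\mu_0\le64\,M^{7/16}N^{3/8}L^{1/4} .
\end{align}

Set $\Lambda=(LM\mu_0^2)^{1/3}$. If $\mu_0<32$, then (\ref{eq:goal}) is clear. If
$\Lambda<4L$, then $\mu_0<8L$, and (\ref{eq:goal}) follows from
$L\le1+\ln(MN)\le2\sqrt{MN}$. We therefore assume that $\mu_0\ge32$ and
$\Lambda\ge4L$.

Use the spectral decomposition to write $\G_V=\G_1+\G_2$, where $\G_1$ carries
the eigenvalues which are at most $\Lambda$ and $\G_2$ carries the others. The
$d\times d$ matrix $\tr_1\G_2$ is p.s.d., and its trace is
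\begin{align}
\tr\G_2\le\frac{\tr\G_V^3}{\Lambda^2}=\frac{Md\mu_0^2}{\Lambda^2}
=\frac{d\Lambda}{L} .
\end{align}
It thus has at most $d/L$ eigenvalues greater than $\Lambda$. Let $V'\subseteq V$
be spanned by its remaining eigenvectors. Then $\dim V'\ge(1-1/L)d>0$, and the
choice of $V$ gives
\begin{align}
\mu(V')\ge(1-1/L)^L\mu_0\ge\mu_0/4\ge8 .
\end{align}

Compressing $\G_1$ and $\G_2$ to $\RR^M\otimes V'$ splits $\G_{V'}$ into two
p.s.d.\ matrices. The first has norm at most $\Lambda$. The partial trace of the
second is the compression of $\tr_1\G_2$ to $V'$, which also has norm at most
$\Lambda$. Hence $\eta=2\Lambda$ is admissible for the code on $V'$, and
$\eta\ge8L$. Applying Corollary \ref{cor:interference} to this code, and using
$\dim V'\le N$, we obtain
\begin{align}
\left(\frac{\mu_0}{4}\right)^3\le64e\,MN\sqrt{16L\Lambda}
=256e\,M^{7/6}NL^{2/3}\mu_0^{1/3} .
\end{align}
Therefore $\mu_0^{8/3}\le2^{16}M^{7/6}NL^{2/3}$, which is (\ref{eq:goal}).

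\end{document}
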